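\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Steiner Systems of Polynomial Order \\ with Arbitrary Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steiner systems are combinatorial designs whose study goes back to the first half of the nineteenth century.
In 2014, Keevash proved that a Steiner system $S(t,k,n)$ exists whenever $n$ is large and satisfies the obvious divisibility conditions.
For fixed $t$, the best published bound on how large $n$ must be is exponential in a power of $k$.
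We show that $n\ge k^{C}$ suffices, where $C$ depends only on $t$.
This holds for every strength $t$ and every block size $k$.

Our starting point is a device of Harvey and Sahami, who repair the few ``bad values'' of a Reed--Solomon codeword to build orthogonal arrays.
We use it to insert prescribed blocks into an algebraic design at polynomial cost.
A second ingredient, based on alternating forms, replaces the R\"odl nibble.
\end{abstract}

\section{Introduction}

A Steiner system $S(t,k,n)$ is a family of $k$-subsets of $[n]=\{1,\dots,n\}$, called blocks, such that every $t$-subset lies in exactly one block.
Counting the blocks through $j$ points shows that
\[
\binom{k-j}{t-j} \text{ divides } \binom{n-j}{t-j} \qquad \forall\, 0\le j<t .
\]
An integer $n$ with this property is \emph{admissible}.
Every admissible $n\ge n_0(t,k)$ is the order of a Steiner system.
This was proved by Wilson \cite{Wilson75} for $t=2$ and by Keevash \cite{K14} in general, and other proofs appear in \cite{GKLO,DP,K24}.
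These results leave open a basic quantitative question.
\begin{quote}
For fixed $t$, how fast must $n_0(t,k)$ grow with $k$? Is a polynomial enough?
\end{quote}
For $t=2$ it grows at least quadratically. Indeed $n=k^2-k+1$ is admissible, but the Bruck--Ryser theorem \cite{BR} excludes it whenever $k\equiv7\pmod 8$.

\paragraph{Previous constructions.}
Chang \cite{Chang} made Wilson's proof effective, with a bound that is more than exponential in $k$.
The best published bound that we know of is due to Keevash \cite{K24}:
\[
n_0(t,k)\le (4k)^{90k(2k)^t\left(6\binom kt\right)^2} .
\]
Finite geometries give much smaller systems, but only for special $k$ and $n$, and their infinite families have $t\le3$.

The exponential bound reflects a real obstacle.
The general proofs cover most $t$-sets by a random process, the R\"odl nibble \cite{Rodl}.
Yet a random $t$-graph of density $1/2$ typically has no clique of size $k$ unless $n\ge 2^{\binom kt/k}$.
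Algebraic packings avoid this obstacle (see \cite{Kuz}), but they are not accurate enough.
A Reed--Solomon code, for example, misses about a $\binom t2/k$ fraction of all $t$-sets, which is far more than absorption methods can repair.

\paragraph{Our results.}
We show that a polynomial is enough.

\begin{theorem}\label{thm:main}
For every $t\ge2$ there is a constant $C$ such that, for all $k>t$ and all admissible $n\ge k^{C}$, a Steiner system $S(t,k,n)$ exists.
\end{theorem}

We make no attempt to optimize $C$.
The proof builds on an idea of Harvey and Sahami \cite{HS}.
A polynomial of degree less than $t$ agrees with $x^t$ in at most $t$ places.
So if the values of $x^t$ are declared bad and are replaced, each codeword changes in at most $t$ coordinates.
They use this to change the alphabet of an orthogonal array.
In Section~\ref{sec:codes} we replace the bad values by the points of a prescribed block.
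Section~\ref{sec:abs} constructs absorbers of polynomial size, and Section~\ref{sec:pack} constructs accurate packings without the nibble.
Section~\ref{sec:multi} decomposes complete multipartite hypergraphs, and Section~\ref{sec:final} proves Theorem~\ref{thm:main}.
The use of an algebraic template is due to Keevash \cite{K14}, and the final absorption step follows the framework of Delcourt and Postle \cite{DP}.

\subsection{Hypergraph Decompositions}

Fix $t\ge2$ and let $k>t$.
Implicit constants depend only on $t$, and on a parameter $\eta$ where one appears.
Since $k\ge3$, constant factors are absorbed into $k^{O(1)}$.
Put $N=k(k-1)\cdots(k-t+1)$.

A \emph{graph} is a set of $t$-sets, called edges, and is identified with its indicator vector.
We also write vectors as polynomials, an edge being the product of its vertices.
The \emph{degree} of a set is the sum of the entries on the edges containing it.
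The \emph{codegree} of a graph is the largest degree of a $(t-1)$-set.
An integer vector is \emph{divisible} if every $j$-set has degree divisible by $\binom{k-j}{t-j}$, for all $j<t$. These moduli all divide $N$.

A \emph{clique} is a $k$-set, or the complete graph on it.
A graph is \emph{decomposable} if it is an edge-disjoint union of cliques.
For a multiset $\Phi$ of signed cliques, $\partial\Phi$ is their signed sum, and $\Phi$ is a \emph{signed decomposition} of $\partial\Phi$.
Every $\partial\Phi$ is divisible.
An \emph{anti-edge on $e$} is a clique containing $e$, with the edge $e$ deleted.

The \emph{box} $K_r[g]$ has $r$ parts of size $g$. A set is \emph{transversal} if it meets each part at most once, and the edges of the box are the transversal $t$-sets.
The edges on $t$ given parts form a \emph{cell}.
If the parts are copies of a vector space $V$ over $\F_q$ and $\alpha_1,\dots,\alpha_r\in\F_q$ are distinct, then the words $(\lambda(\alpha_i))_{i\le r}$, for $\lambda\in V[x]_{<t}$, cover each edge exactly once.
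Here the subscript bounds the degree.

We use the following facts.
\begin{itemize}
\item[(F1)] On at least $k+t$ vertices, every divisible vector has a signed decomposition \cite{GJ,Wilson73}.
\item[(F2)] If $e\subseteq U$ and $|U|=k+t$, then $Ne=\sum_Z \gamma_{|e\setminus Z|}\,Z$, summed over the cliques $Z\subseteq U$, where $\gamma_j=(-1)^j(t-j)!\,(k-t+j-1)!/(k-t-1)!$ \cite{Wilson73,KLP}.
\item[(F3)] An \emph{octahedron} $\prod_{i\le t}(x_i-y_i)$, on $2t$ distinct vertices, is a signed sum of $2^t$ cliques: add the same $k-t$ further vertices to each of its edges.
\item[(F4)] (Local lemma \cite{MR}.) Consider finitely many events determined by independent variables. Suppose that for each event, the events sharing a variable with it, itself included, have total probability at most $1/4$. Then some outcome avoids them all.
\item[(F5)] If a function of a uniform permutation of at most $n$ points changes by at most $2$ under a transposition, then it exceeds its mean by $n^{2/3}$ with probability $e^{-\Omega(n^{1/3})}$ \cite{McD}.
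\end{itemize}

\begin{lemma}\label{lem:local}
On $h\ge k+t$ vertices there is a family $\cG$ of $h^{O(1)}$ cliques such that every divisible $J$ is an integer combination of $\cG$ with coefficients of absolute value at most $h^{O(1)}\|J\|_\infty$.
\end{lemma}
\begin{proof}
Keep adding a clique that enlarges the group generated modulo $N$. This stops within $h^t\log_2N$ steps.
By (F1), $J$ is congruent modulo $N$ to a combination of these cliques with coefficients in $[0,N)$.
Correct each edge using (F2), and include in $\cG$ the cliques that this requires.
\end{proof}

\section{The abstract construction using codes}\label{sec:codes}

In this section we show that a box stays decomposable when a suitable sparse graph is removed.
A signed decomposition may use vertices outside the host graph.
We call these \emph{fresh}, and call the vertices of the host \emph{roots}.
When the host is $K_r[g]$, a multiset of sets is \emph{$(D,\theta)$-sparse} if each fresh vertex lies in at most $D$ members and each set of $j$ roots, $0\le j<t$, lies in at most $\theta g^{t-j}$ members.

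\begin{lemma}\label{lem:box}
There is a constant $C_0$ such that the following holds.
Let $q\ge r\ge k$ with $q$ a prime power, and suppose that $K_r[b]$ is decomposable.
Let $D\ge1$, $\theta=(Dqb)^{-C_0}$ and $g=bq^d\ge\theta^{-3}$.
Let $H\subseteq K_r[g]$ have a $(D,\theta)$-sparse signed decomposition $\Phi$ in which the roots of each clique are transversal. Assume that either
\begin{itemize}
\item[(i)] $r\ge k^{C_0}D$, or
\item[(ii)] $r=k$, and the fresh vertices can be assigned to parts so that all cliques of $\Phi$ are transversal.
\end{itemize}
Then $K_r[g]\setminus H$ is decomposable.
\end{lemma}

The idea is as follows.
The box is decomposed by a Reed--Solomon code, and we wish to make a given clique $Z$ into a block.
The smallest sub-box that contains $Z$ and is a union of codewords usually has exponential size.
Instead we take a small random sub-box with parts of size $q$, and put the points of $Z$ in place of the bad values $x^t$.
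The modified sub-box has a decomposition containing $Z$.
It also has one in which each block has at most $t$ altered coordinates.
Each such block lies in a sub-box of dimension at most $t$, and so can be produced cheaply.

The cliques $Z$ come from the next lemma, a quantitative form of the absorbers in \cite{DKP,K24}.

\begin{lemma}\label{lem:absorber}
Let the graph $L$ have a signed decomposition $\Phi$.
There is a graph $A$, each edge of which contains a new vertex, such that $A$ has a decomposition $\cA$ and $A\cup L$ is decomposable.
Moreover $A$ is a union of gadgets, one for each $Q\in\Phi$, such that:
\begin{itemize}
\item the gadget of $Q$ has $k^{O(1)}$ vertices, each of them new or in $Q$, and each new vertex lies in at most two gadgets;
\item each clique of $\cA$ lies in a gadget, and so does each pair of edges with the same new vertices;
\item a $k$-colouring that makes the cliques of $\Phi$ rainbow extends to one that makes all edges of $A$ rainbow.
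\end{itemize}
\end{lemma}
\begin{proof}
Take a prime $p\in[k,2k]$. The box $K_k[p]$ has the decompositions $\Upsilon^-=\F_p[x]_{<t}$ and $\Upsilon^+=x^t+\Upsilon^-$.
Fix $Q\in\Upsilon^+$. Each edge $e\subseteq Q$ lies in some $Q_e\in\Upsilon^-$, and $Q_e\cap Q=e$.
For each $e$, attach another copy of the box by identifying a clique of its $\Upsilon^+$ with $Q_e$. Let $Q'_e$ be the clique of its $\Upsilon^-$ containing $e$.
After cancelling the $Q_e$, the positive cliques decompose the union, and so do the negative cliques.

Let $\Gamma_Q$ be this union with the edges of all $Q'_e$ removed, and let $\nabla Q$ be the union of the anti-edges $Q'_e-e$.
Then $\Gamma_Q$ and $\Gamma_Q\cup\nabla Q$ are decomposable and $k$-partite.
The sets $Q'_e\setminus e$ are disjoint from $Q$ and from each other.
The copy attached for $e$ meets $V(\nabla Q)$ only in $Q'_e$, so every edge of $\Gamma_Q$ has a vertex outside $V(\nabla Q)$.

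Build the gadget $\Gamma_Q\cup\nabla Q$ on new vertices for each $Q\in\Phi$.
For each $t$-set $e$, match the negative cliques of $\Phi$ containing $e$ with positive ones. One positive clique is left over if $e\in L$, and none otherwise.
Identify the two anti-edges on $e$ in each matched pair, and call the result $A$.

To decompose $A$, use $\Gamma_Q\cup\nabla Q$ for positive $Q$ and $\Gamma_Q$ for negative $Q$.
To decompose $A\cup L$, do the opposite, and join each $e\in L$ to its unmatched anti-edge.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
Write $x\lesssim y$ if $x\le(Dqb)^{O(1)}y$, with an exponent independent of $C_0$.
Let $V=\F_q^d$, so $|V|\ge\theta^{-2}$.
Cut each part into \emph{blobs} of size $b$, and index the blobs of each part by $V$, using independent uniform bijections.
Each $\lambda\in V[x]_{<t}$ selects one blob per part, and hence a copy of $K_r[b]$, which we call a \emph{tile}.
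The tiles partition the box.

\emph{Blocked tiles.}
A tile is \emph{blocked} if it contains an edge of $H$.
A \emph{pencil} is a set $\{\lambda+hv:v\in V\}$ with $0\ne h\in\F_q[x]_{<t}$.
For instance, the tiles through a transversal $(t-1)$-set form a pencil.
We claim that, for some choice of bijections, the blocked fraction of every pencil is $\lesssim\theta$.

Any $t-1$ blobs extend to an edge of $H$ through at most $\theta_1|V|$ blobs, where $\theta_1=kb^t\theta$.
Fix a pencil and a cell. The cell has a part $i$ with $h(\alpha_i)\ne0$.
Condition on all bijections except that of part $i$.
The probability that at least $y$ tiles of the pencil are blocked in this cell is at most $(\theta_1|V|)^y/y!$, which is at most $2^{-y}$ for $y=\lceil6\theta_1|V|\rceil$.
There are at most $(qr|V|)^t$ choices of pencil and cell, so the claim follows. Fix such bijections.

Let $L$ be the union of the blocked tiles, minus $H$.
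Decomposing those tiles and subtracting $\Phi$ gives a signed decomposition of $L$.
Apply Lemma~\ref{lem:absorber} to obtain $A$ and $\cA$.
Then $A$ is $(D',\theta')$-sparse with $D'=k^{O(1)}D$ and $\theta'\lesssim\theta$.
Assign the fresh vertices to parts so that all edges of $A$ are transversal. This is done greedily in case (i), and by Lemma~\ref{lem:absorber} in case (ii).

\emph{Requests.}
Map each fresh vertex independently to a uniform vertex of its part.
For $e\in A$, let $\lambda_e$ be the tile containing its image.
Given all but one of the fresh vertices of $e$, the tile $\lambda_e$ is uniform on a pencil.

For each $Z\in\cA$, choose $c\in V[x]_{<t}$ and $u\in V$ uniformly and independently.
Let $I$ be the set of parts of $Z$, and let $z_i\in V$ be its blob in part $i$.
For $i\in I$ and $f\in\F_q[x]_{<t}$, define
\[
w_i=z_i-c(\alpha_i)-\alpha_i^tu,\qquad I_f=\{i\in I: f(\alpha_i)=\alpha_i^t\}.
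\]
The set $I_f$ of bad coordinates has size at most $t$. The \emph{requests} of $Z$ are the tiles
\begin{equation}\label{eq:req}
c+fu+\sum_{i\in I_f}h_iw_i,\qquad f,h_i\in\F_q[x]_{<t}.
\end{equation}
There are at most $q^{t+t^2}$ of them.

Let $e$ be an edge of $Z$ whose parts include $I_f$, and let $T(\psi)=\psi-\sum_{i\in I_f}h_i\psi(\alpha_i)$.
Then \eqref{eq:req} equals $\lambda_e+T(c+fu-\lambda_e)$.
We have $T=0$ exactly when $|I_f|=t$ and the $h_i$ are the Lagrange polynomials.
So each edge $e$ of $Z$ gives one \emph{principal} request, namely $\lambda_e$.
Given the images of all vertices, any other request is uniform on $\lambda_e+E\otimes V$, where $E\ne0$ is the image of $T$ on $\F_q[x]_{<t}$.
This coset is a disjoint union of pencils.
Hence each request is blocked with probability $\lesssim\theta$.

Fix a tile $\mu$. It has at most $(rb)^j$ sets of $j$ roots, so
\[
\sum_{e\in A}\Pr[\lambda_e=\mu]\le\sum_{j<t}(rb)^j\,\theta'g^{t-j}|V|^{j-t}\lesssim\theta .
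\]
Average this bound over $\mu+E\otimes V$ and sum over the at most $q^{t^2}$ spaces $E$. We get
\begin{equation}\label{eq:spread}
\mathbb{E}\,[\text{number of requests equal to }\mu]\lesssim\theta .
\end{equation}

\emph{Bad events.} We avoid three kinds of event.
\begin{enumerate}
\item A request is blocked.
\item Requests of two different cliques $Z,Z'$ coincide.
Fix the request of $Z$. The cliques $Z'$ sharing no fresh vertex with $Z$ contribute total probability $\lesssim\theta$, by independence and \eqref{eq:spread}.
There are $\lesssim1$ other cliques, and we claim that each of their requests contributes at most $1/|V|$.
This is clear unless both requests are principal, say $\lambda_e$ and $\lambda_{e'}$.
If one edge has a fresh vertex that the other lacks, expose that vertex last.
Otherwise their roots lie in one clique of the signed decomposition of $L$. Then $e\cup e'$ is transversal and has more than $t$ vertices, and we expose any of its fresh vertices last.
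\item For some $Z$ we have $u=\sum_{i\in I}\beta_iw_i$, where $\beta\in\F_q^I$ has at most $2t$ nonzero entries. This equation reads
\[
\Big(1+\sum\beta_i\alpha_i^t\Big)u+\sum\beta_ic(\alpha_i)=\sum\beta_iz_i .
\]
If the left side vanishes identically in $(c,u)$, then $\beta$ has more than $t$ nonzero entries, so the right side involves a fresh vertex.
In either case the probability is $1/|V|$. There are $\lesssim1$ choices of $\beta$.
\end{enumerate}
Each event depends on at most $2k+4$ variables, and the events involving a given variable have total probability $\lesssim\theta$.
For large $C_0$, (F4) gives an outcome avoiding them all.
In particular, the edges of $A$ land in distinct unblocked tiles.

\emph{The exchange.}
Fix $Z$, and regard blobs as points.
Let $W_f$ be the span of $\{w_i:i\in I_f\}$.
The requests with a given $f$ decompose the sub-box with parts $c(\alpha_j)+f(\alpha_j)u+W_f$, for $j\le r$.
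For $f\ne f'$ these sub-boxes share no tile, because $u\notin W_f+W_{f'}$.
Let $Y_f$ be the word with entry $z_j$ for $j\in I_f$, and $c(\alpha_j)+f(\alpha_j)u$ elsewhere.
It lies in the sub-box of $f$. Translate the decomposition of that sub-box so that it contains $Y_f$.

The words $Y_f$ decompose a box whose $j$th part is $c(\alpha_j)+\F_qu$, except that $z_j$ replaces $c(\alpha_j)+\alpha_j^tu$ when $j\in I$.
These parts have $q$ distinct points, as the third kind of event was avoided.
Decompose this box by $x^t+\F_q[x]_{<t}$ instead. The word belonging to $x^t$ contains $Z$.

Different cliques use different tiles, so we can make all these exchanges at once.
The union of the unblocked tiles is now partitioned into copies of $K_r[b]$, with the image of each $Z\in\cA$ in its own copy.
By symmetry, that copy has a decomposition containing the image of $Z$.
Thus the unblocked tiles minus the image of $A$ form a decomposable graph.
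The rest of $K_r[g]\setminus H$ is the image of $A\cup L$, which is decomposable too.
\end{proof}

\section{Construction of absorbers using subdivision}\label{sec:abs}

We next construct sparse signed decompositions, and an absorber that works for many graphs at once.
Let $R$ be a graph, whose vertices are the roots.
A multiset of sets is \emph{$D$-local} if each fresh vertex lies in at most $D$ members, and each member can be assigned to an edge of $R$ containing all of its roots, with at most $D$ members per edge.

\begin{theorem}\label{thm:omni}
Let $\eta>0$ and let $R$ have at most $h$ edges. For some $D=k^{O(1)}h^\eta$ the following exist.
\begin{itemize}
\item[(a)] A $D$-local multiset $\cQ$ of signed cliques that contains a signed decomposition of every divisible $L\subseteq R$.
\item[(b)] A $D$-local graph $A$, with a fresh vertex in every edge, such that $A\cup L$ is decomposable for every divisible $L\subseteq R$.
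\end{itemize}
\end{theorem}

Part (b) is an omni-absorber in the sense of \cite{DP}, from which we also take the ``fake edges'' used below. The point here is the polynomial dependence on $k$.

The main step is to cut $L$ into small divisible pieces.
For $s\le t$, call a vector over $\Z/N$ indexed by $s$-sets \emph{divisible} if the degree of each $j$-set is a multiple of $\binom{k-t+s-j}{s-j}$.
Links of divisible vectors are divisible.
If $J$ is divisible, $s<t$, and $y,y'$ are distinct vertices not occurring in $J$, then $(y-y')J$ is divisible.
A family of vertex sets, called \emph{bags}, \emph{carries} an $s$-graph $R$ to $R'$ if every divisible vector supported on $R$ is a divisible vector supported on $R'$, plus divisible vectors each supported inside a bag.

\begin{lemma}\label{lem:bags}
Let $0\le s\le t$ and $\eta>0$. Every $s$-graph $R$ with at most $h$ edges is carried to the empty graph by a $D$-local family of bags of size at most $D$, where $D=k^{O(1)}h^\eta$.
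\end{lemma}

The proof makes all degrees small, draws the graph in Euclidean space with short edges, and then shrinks the picture.
The subdivision is the chromatic subdivision of \cite{HerS}, and the drawing is in the spirit of \cite{GG}.

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial.
Take $\eta'$ much smaller than $\eta$.
Call a quantity \emph{small} if it is at most $k^{O(1)}h^{c\eta'}$, where $c$ depends only on $t$ and the exponent of $k$ may depend on $\eta'$.

\emph{Step 1: removing the roots.}
We carry $R=R_s$ to $R_{s-1},\dots,R_0$ in turn, where the edges of $R_j$ have at most $j$ roots.
Let $j\ge1$. For each set $S$ of $j$ roots, apply induction to the link of $S$ in $R_j$, which contains no roots.
For each resulting bag $\beta$, create fresh vertices $x_\beta$ for $x\in S$, and form the bag $\beta\cup S\cup\{x_\beta:x\in S\}$.
If a divisible vector has link $\sum_\beta J_\beta$ at $S$, subtract
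\begin{equation}\label{eq:subtract}
\sum_\beta J_\beta\prod_{x\in S}(x-x_\beta).
\end{equation}
This clears the edges containing $S$ and creates only edges with fewer than $j$ roots.
Let $R_{j-1}$ consist of the $s$-sets with fewer than $j$ roots that lie in $R_j$ or inside a new bag.
There are $s$ rounds, so the bags are small, and the bags and the graphs $R_j$ are $D$-local for a small $D$.

Thus $R_0$ has small vertex degrees, and $|R_0|/|R|$ is small.
Later bags contain no roots. So it suffices that they are small, that each vertex lies in a small number of them, and that their number divided by $|R|$ is small.

\emph{Step 2: shortening the edges.}
To \emph{subdivide} a graph, run Step 1 with all of its vertices as roots, with two changes.
Use the whole link of $S$ as a single bag, writing $x_S$ for the new vertices.
Add to the next graph only those edges that can occur in \eqref{eq:subtract}.
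Each resulting edge consists of vertices $x_S$ whose sets $S$ form a chain inside an old edge.
So the number of edges and the maximum degree grow by a factor $O(1)$.
The size of a bag, and the number of bags at a vertex, are at most a constant times the old maximum degree.

Let $\rho=k^2h^{\eta'}$. Place the vertices of $R_0$ independently and uniformly in $[0,\rho]^a$, and place each $x_S$ at the barycentre of $S$.
As with barycentric subdivision, each round multiplies the $\ell_\infty$-diameters of edges by at most $1-1/s$.
After $\lceil s\ln\rho\rceil$ rounds we reach a graph $R'$ with small degrees, whose edges have diameter at most $1$.

Each vertex of $R'$ is a fixed convex combination of the vertices of an edge of $R_0$, its \emph{ancestor}. Each ancestor has a small number of descendants.
Some weight in the combination is at least $1/s$.
So two vertices with disjoint ancestors fall in the same unit lattice cube with probability at most $(s/\rho)^a$.
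If $a$ is a large enough constant, depending on $\eta'$, there is a placement in which this never happens.
The ancestors represented in a cube then intersect pairwise, so every cube holds a small number of vertices.

\emph{Step 3: shrinking.}
Greedily colour $R'$ with a small number of colours so that each edge is rainbow.
Map a vertex of colour $\chi$ at position $z$ to a fresh vertex $(0,\chi,\lfloor z\rfloor)$.
Then repeatedly map $(i,\chi,z)$ to $(i+1,\chi,\lfloor z/2\rfloor)$, until all positions are zero.
These $O(\log\rho)$ maps have small fibres and are injective on each edge.
Edges keep diameter at most $1$, so all the image graphs have small degrees.

Perform each map one vertex at a time.
Replacing $y$ by its image $y'$ subtracts $(y-y')J$, where $J$ is the current link of $y$.
The colouring ensures that $y'$ does not occur in $J$, so this vector is divisible.
It lies in the bag formed by $y$, its neighbours before the map, and their images.
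The last graph has at most one vertex per colour and forms a single bag.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:omni}]
Apply Lemma~\ref{lem:bags} with a smaller $\eta$, obtaining a bound $D_0$, and add $k+t$ fresh vertices to each bag.
Modulo $N$, any divisible $L\subseteq R$ is a sum of divisible pieces on the bags.
Lift the pieces to integer vectors with entries in $[0,N)$.
The error on each edge is a multiple of $N$, and we add it to one piece whose bag contains the edge.
The pieces remain divisible and have entries $O(ND_0)$.
Now (a) follows from Lemma~\ref{lem:local}, by taking $(kD_0)^{O(1)}$ copies of $\cG$ with each sign in each bag.

For (b), take $\cQ$ from (a), again with a smaller $\eta$.
For each $Q\in\cQ$ and each edge $e\subseteq Q$, create an anti-edge on $e$ with its own fresh vertices. Let $\nabla Q$ be the union of those belonging to $Q$.
If $Q$ is negative, also create a \emph{fake edge} on each such $e$: take another anti-edge on $e$ and replace each of its edges by an anti-edge, always using fresh vertices.
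Modulo divisible vectors, an anti-edge on $e$ equals $-e$ and a fake edge equals $e$.
So each $\nabla Q$ is divisible, and so is the union of any fake edge and any anti-edge on the same $e$.
Give each of these divisible graphs its own absorber with $k^{O(1)}$ vertices, using Lemmas~\ref{lem:local} and~\ref{lem:absorber}.
Let $A$ be the union of the graphs $\nabla Q$, the fake edges and the absorbers.
Locality of $\cQ$ bounds the number of its cliques through each $t$-set, so $A$ is $D$-local.

Let $L=\partial\Phi$ with $\Phi\subseteq\cQ$.
Absorb $\nabla Q$ for every negative $Q\in\Phi$ and every positive $Q\in\cQ\setminus\Phi$.
If $e$ lies in $\nu$ negative cliques of $\cQ$, then exactly $\nu+L(e)$ anti-edges on $e$ remain.
Absorb $\nu$ of them together with the $\nu$ fake edges. If $e\in L$, the last one forms a clique with $e$.
The unused absorbers are decomposable by themselves.
\end{proof}

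\section{Construction of packings using alternating forms}\label{sec:pack}

A \emph{packing} is a family of edge-disjoint graphs on $[n]$, and its \emph{leave} is the graph of uncovered $t$-sets.
The result of this section takes the place of the nibble.

\begin{theorem}\label{thm:pack}
There is $\gamma>0$ such that, if $t<k\le n^\gamma$, then some packing of cliques has a leave of codegree at most $n^{1-\gamma}$.
\end{theorem}

Split $[k]$ into $c=O(1)$ classes.
The \emph{type} of a $t$-subset records how many of its points lie in each class. Let $H_\tau$ be the graph of $t$-subsets of type $\tau$.
A \emph{kit} consists of one copy of each $H_\tau$, and these copies may be placed anywhere, without regard to each other.
Kits are easy to pack. Most of their edges lie in complete $t$-partite graphs, and these can fill whatever space the other types leave.
We then use alternating forms to assemble kits into cliques.

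\begin{lemma}\label{lem:kits}
For a suitable partition of $[k]$ into $O(1)$ classes and all $p\ge k^{O(1)}$, a set of $p$ points carries $b$ edge-disjoint kits, where $b\binom kt\ge(1-k^{O(1)}/\sqrt p)\,p^t/t!$.
\end{lemma}
\begin{proof}
Use $c=\min\{k,\,t(12t)^t\}$ classes of nearly equal size. Call a type \emph{rainbow} if it involves $t$ classes.
Choose a prime $g\in[\sqrt p/2,\sqrt p]$. Let $y=\lfloor p/g\rfloor$ and $b_0=\lfloor\binom yt/\binom kt\rfloor\le(3y/k)^t$.

We first pack the non-rainbow graphs of $b_0$ kits on $[y]$. There is nothing to do if $c=k$.
Otherwise there are at most $tc^{t-1}b_0$ such graphs, each on at most $s=t\lceil k/c\rceil\le2tk/c$ vertices.
A Reed--Solomon code over a prime in $[y/2s,y/s]$ gives at least $(y/2s)^t$ edge-disjoint $s$-sets. By the choice of $c$, each graph can have its own.
To each rainbow graph of each kit, assign as many unused $t$-subsets of $[y]$ as it has edges. The choice of $b_0$ allows this.

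Now replace each point by $g$ points.
Using polynomials over $\F_g$, each non-rainbow copy yields $g^t$ edge-disjoint copies.
A rainbow $H_\tau$ is complete $t$-partite, so each $t$-set assigned to it yields at least $(g-k)^t/|H_\tau|$ copies.
Hence we may take $b=b_0(g-k)^t$.
\end{proof}

Let $W$ be the space of alternating $(t-1)$-forms on $\F_p^d$. For $v_j\in\F_p^d$ and $w_j\in W$, define
\[
\varphi(v_1,\dots,v_t;w_1,\dots,w_t)=\sum_{j=1}^t(-1)^{j-1}w_j(v_1,\dots,\widehat{v_j},\dots,v_t).
\]

\begin{lemma}\label{lem:forms}
Let $p>2k^t$ be prime. Let any $t$ of $v_1,\dots,v_k\in\F_p^d$ be independent, and let $\Omega$ be an alternating $t$-form.
There is a set of $|W|^t/p$ words $w\in W^k$ whose restriction to each $t$-set $e\subseteq[k]$ is a bijection onto the hyperplane $\varphi(v_e;w_e)=\Omega(v_e)$.
\end{lemma}
\begin{proof}
For a linear map $\Psi:\F_p^d\to W$, the expression $\varphi(x_1,\dots,x_t;\Psi x_1,\dots,\Psi x_t)$ is an alternating $t$-form.
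Consider the affine space of maps $\Psi$ for which this form is $\Omega$.
We claim that $(\Psi v_i)_{i\in e}$ ranges over the whole hyperplane of $e$.

Extend $v_e$ to a basis. There is one equation for each $t$-subset of the basis, and different equations involve disjoint coordinates of $\Psi$.
The equation for $v_e$ defines the hyperplane.
Every other equation can be met by adjusting $\Psi$ at a basis vector outside $v_e$. This proves the claim.

Take a random affine map from $\F_p^{t\dim W-1}$ into this affine space.
For a given $e$, it fails to induce a bijection onto the hyperplane with probability at most $2/p$.
So some such map works for all $e$, and we use the words $(\Psi v_i)_{i\le k}$ from its image.
\end{proof}

\begin{lemma}\label{lem:avg}
There is $\gamma>0$ such that, if $t<k\le n^\gamma$, then some packing of cliques covers at least $(1-n^{-\gamma})n^t/t!$ edges.
\end{lemma}
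\begin{proof}
Let $p\ge k^{O(1)}$ be prime, and place $b$ kits on $\F_p$ by Lemma~\ref{lem:kits}.
Let $\ell_{u,\tau}$ be the embedding of $H_\tau$ in kit $u$, extended by zero to $[k]$.
We construct a packing on $\F_p\times\F_p^d\times W^t$, for a constant $d$.
A block consists of the points $(z_i,v_i,w_i^0,\dots,w_i^{t-1})$, $i\in[k]$, and is specified by three choices.

First choose a kit $u$ and $f\in\F_p[x]_{<t}$ such that the values $z_i=f(i)$ are distinct.
For a tuple $(i_1,\dots,i_t)$ of type $\tau$ and $0\le a<t$, set
\begin{equation}\label{eq:label}
\Lambda_a(i_1,\dots,i_t)=\prod_{j<j'}(z_{i_j}-z_{i_{j'}})\cdot\sum_{j=1}^t\ell_{u,\tau}(i_j)\,z_{i_j}^a .
\end{equation}
Let $y_i\in\F_p^m$ list the numbers $1_K(i)z_i^h$ and $1_K(i)z_i^h\ell_{u,\tau}(i)$, over all classes $K$, types $\tau$ and $0\le h\le2t$.
Then $m=O(1)$. Any $t$ of the $y_i$ are independent, by the Vandermonde determinant.
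Each $\Lambda_a$ is antisymmetric and is a multilinear function of $y_{i_1},\dots,y_{i_t}$.
As $p>t$, it is given by an alternating form on $\F_p^m$.

Second, let $d=2m$ and regard $\F_p^m$ as a subspace of the field $\F_{p^d}=\F_p^d$.
Choose a map $G(y)=\sum_{h<t}g_hy^{p^h}$, with $g_h\in\F_{p^d}$, that is injective on $\F_p^m$, and set $v_i=G(y_i)$.
Maps of this form make up a Gabidulin code \cite{Gab}: each is determined by its values on any $t$ independent vectors, since a nonzero one has at most $p^{t-1}$ roots.
At most a $p^{m-d}$ fraction of them fail to be injective on $\F_p^m$.
For each $(u,f,G)$, fix alternating forms $\Omega_a$ on $\F_p^d$ with $\Omega_a(v_{i_1},\dots,v_{i_t})=\Lambda_a(i_1,\dots,i_t)$.

Third, for each $a$ choose a word $w^a$ from the set that Lemma~\ref{lem:forms} gives for $\Omega_a$.

Any $t$ points of a block determine all these choices.
Indeed, evaluating $\varphi$ on them gives $\Lambda_0,\dots,\Lambda_{t-1}$.
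Their $z$-coordinates are distinct, so \eqref{eq:label} gives the value $\ell_{u,\tau}(i_j)$ for each point.
The kits are edge-disjoint, so these values determine $u$, $\tau$ and the indices $i_j$.
We then recover $f$, next $G$, and finally the words $w^a$.

So the blocks form a packing on $n_1=p^{1+d}|W|^t=p^{O(1)}$ points. Their number is at least
\[
(1-k^2/p)\cdot b\,p^t\,p^{dt}\,(|W|^t/p)^t=(1-k^2/p)\,b\,n_1^t/p^t ,
\]
and they cover at least $(1-k^{O(1)}/\sqrt p)\,n_1^t/t!$ edges.

Given $n$, take $p=n^{\Omega(1)}$ with $n_1\le\sqrt n$.
With $x=n/n_1$, there is a prime $g\in[x-x^{2/3},x]$ \cite{Ingham}.
Replace each point by $g$ points, and decompose each resulting $K_k[g]$ by polynomials.
\end{proof}

It remains to spread the leave evenly.

\begin{lemma}\label{lem:shuffle}
Let $n$ be large, and consider subsets $B\subseteq[n]$ of size at most $2\sqrt n$, no two sharing $t$ points.
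Suppose each carries a graph with at most $\varepsilon\binom{|B|}t$ edges.
After permuting each graph within its set, their union can be made to have codegree at most $\varepsilon n+n^{0.9}$.
\end{lemma}
\begin{proof}
Use independent uniform permutations.
The degree of a $(t-1)$-set is a sum of independent variables with total mean at most $\varepsilon n$.
Their ranges are at most $2\sqrt n$ and sum to at most $n$.
Apply Hoeffding's inequality and a union bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
We use induction on $t$, starting from the trivial case $t=1$.
Take a prime $p\in[\sqrt n,2\sqrt n]$ and identify $[n]$ with a subset of $\F_p^2$.
The \emph{core} of a set consists of its points that share a column with another of its points.
For each possible core $S$ with $|S|<t$, we build a packing $\cP_S$ of cliques with core $S$.

For $S=\emptyset$, use the curves $y=f(x)$ with $\deg f<t$, restricted to $[n]$.
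They cover each $t$-set with empty core once.
Ignore the curves with fewer than $n^{1/4}$ points, and pack the others using Lemmas~\ref{lem:avg} and~\ref{lem:shuffle}.
Every $(t-1)$-set with empty core then lies in at most $n^{1-\Omega(1)}$ uncovered edges.

For $|S|\ge2$, induction gives a packing of strength $t-|S|$ and block size $k-|S|$ on $[n]\setminus S$.
Permute it uniformly, independently for each $S$, and add $S$ to every block. Call this $\cP'_S$, and let $\cP_S$ consist of its blocks with core $S$.
Let $T$ be a $(t-1)$-set with core $S$, and condition on the positions of its points.
The expected number of blocks through $T$ with a larger core is $O(k^2\sqrt n)$.
By (F5), with high probability this number is at most $2n^{2/3}$ for all $T$.

An edge of a block of $\cP'_S$ is \emph{stray} if it does not contain $S$.
Delete from each $\cP_{S_0}$ all blocks that contain a stray edge of some $\cP'_S$ with $S\ne S_0$.
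A non-stray edge of $\cP_S$ has core $S$, so the surviving blocks together form a packing.

Fix a $(t-1)$-set $T$ with core $S_0$, and condition on $\cP_{S_0}$.
Let $Y_S$ count its blocks through $T$ that are deleted because of $S$. These variables are independent.
If $|S\setminus e|=a\ge1$, then $e$ is a stray edge of $\cP'_S$ with probability at most $(2k/n)^a$.
For a given $e$ there are $O(n^{a-1/2})$ such cores, since a point of $S\setminus e$ shares a column with another point of $S$.
Hence $\sum_S\mathbb{E}Y_S\le k^{O(1)}\sqrt n$.

Next condition on the positions of $T\setminus S$ in the permutation for $S$.
At most $t$ blocks through $T$ meet $S\setminus T$.
In any other block, every edge has a point outside $S\cup T$. Exposing that point last shows that the edge is stray with probability at most $2k/n$.
So the conditional mean of $Y_S$ is $k^{O(1)}$.
The blocks through $T$ are disjoint outside $T$, so a transposition changes $Y_S$ by at most $2$.
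By (F5), with high probability $Y_S\le2n^{2/3}$ for all $S$ and $T$.
By the Chernoff bound, $\sum_S\min\{Y_S,2n^{2/3}\}\le n^{0.9}$ for all $T$ with high probability.
Each deleted block uncovers at most $k$ edges through $T$, and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:boxes}
There is $\gamma>0$ such that, if $M>t$ and $Mg\le n^\gamma$, then some packing of copies of $K_M[g]$ has a leave of codegree at most $n^{1-\gamma}$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:pack} with a block size $s=n^{\Omega(1)}$ that is a multiple of $g$ and is at most $\sqrt n$.
Pack $M$-sets on $s/g$ points by Lemma~\ref{lem:avg}, and replace each point by $g$ points.
Put a copy of this packing in each block, and apply Lemma~\ref{lem:shuffle} to the leaves.
\end{proof}

\section{Construction of multipartite designs}\label{sec:multi}

To use Lemma~\ref{lem:box} with many parts, we need one decomposable box of polynomial size.

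\begin{theorem}\label{thm:multi}
Let $q\in[k,2k]$ be prime. For every admissible $M\ge k^{O(1)}$ there is a power $m\le M^{O(1)}$ of $q$ such that $K_M[m]$ is decomposable.
\end{theorem}

We use a form of the block spreading method of Wilson and Blanchard \cite{Wilson75,Bla}.
Identify the parts of $K_M[m]$ with $\F_m$, and fix distinct $\alpha_1,\dots,\alpha_M\in\F_m$.
The \emph{label} of an edge is the coefficient of $x^{t-1}$ in its interpolating polynomial.
In a given cell it has the form $\sum_ic_iy_i$ with all $c_i\ne0$.
A \emph{layer} is the set of edges with a given cell and label. It has codegree $1$.

The translates of a transversal clique by $\F_m[x]_{<t-1}$ form a \emph{bundle}.
They decompose the union of the layers of that clique's edges.
Suppose the clique is chosen uniformly on given parts, possibly subject to containing a given edge.
Then each of its other edges has a uniform label.
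This proves the following.
\begin{itemize}
\item[($*$)] If fewer than $m/k^t$ layers are forbidden in each cell, then any $k$ parts carry a bundle avoiding them. In one cell we may instead prescribe the layer.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
By Theorem~\ref{thm:pack}, there is a packing $\cP$ on $[M]$ whose leave $L$ has codegree at most $\varepsilon M$, where $\varepsilon=M^{-\gamma}$.
Let $m$ be the least power of $q$ exceeding a large constant power of $M$, and let $a=\lfloor\sqrt\varepsilon\,m\rfloor$.

\emph{Covering the leave.}
We claim that there is a multiset $\cZ$ of cliques on $[M]$ with the following two properties.
It covers each edge of $L$ exactly $m$ times and every other $t$-set exactly $a$ times.
Also, each edge of $L$ lies in at most $a$ members that contain a second edge of $L$.

We first find fractional weights, as in \cite{BKLMO}.
Average (F2) over all $U\supseteq e$.
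This writes any real vector $w$ as $\sum_Zx_w(Z)Z$, where $x_w(Z)=\sum_ew(e)\psi(|e\setminus Z|)$ and
\[
\psi(j)=\frac{\gamma_j}N\binom k{t-j}\Big/\binom{M-t}{k-t+j}.
\]
With $u=1/\binom{M-t}{k-t}$, we have $\psi(0)=u$ and $|\psi(j)|\le k^{O(1)}M^{-j}u$.
By symmetry, the all-ones vector $\mathbf 1$ gets the constant weight $u$.

Let $\cZ_0$ consist of $\lceil m^{3/4}\rceil$ copies of the family $\cG$ from Lemma~\ref{lem:local}, so $|\cZ_0|\le\varepsilon m$.
Put $w=a\mathbf 1+(m-a)L-\partial\cZ_0$. This vector is divisible because $M$ is admissible.
For $j\ge1$, at most $k^t\varepsilon M^j$ edges $e\in L$ have $|e\setminus Z|=j$. Therefore
\[
0\le(a-k^{O(1)}\varepsilon m)u\le x_w(Z)\le3k^tmu .
\]
Take each $Z$ a Poisson number of times, independently, with mean $x_w(Z)$.
At most a $2k^t\varepsilon$ fraction of the cliques through an edge contain another edge of $L$.
By Chebyshev's inequality, some outcome covers every $e$ within $m^{2/3}$ of $w(e)$ times, and uses at most $k^{O(1)}\varepsilon m$ such cliques through each $e$.
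The error is divisible, so it is a combination of $\cG$ with coefficients at most $M^{O(1)}m^{2/3}\le m^{3/4}$.
Adding $\cZ_0$ and this correction proves the claim.

Now choose edge-disjoint bundles, one on each member of $\cZ$, using ($*$).
First treat the members that do not have exactly one edge of $L$. These use at most $a$ layers in each cell.
Then treat the others, prescribing an unused layer in the cell belonging to $L$.
At the end, the cells of $L$ are fully covered, and every other cell has exactly $a$ used layers.

\emph{Filling the boxes.}
Fix a block of $\cP$, and let $H$ be the union of the used layers in its box $K_k[m]$.
It remains to decompose $K_k[m]\setminus H$.
The polynomials whose coefficient of $x^{t-1}$ lies in a fixed $a$-set decompose a graph $H_0$ with $a$ layers per cell.
So $H-H_0$ is a sum of at most $a$ differences of two layers in each cell.

Consider one such difference, with labels $\ell\ne\ell'$.
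Cut the cell into products of cosets of the lines $\F_q\cdot(\ell-\ell')/c_i$.
Let $J$ be the restriction of the difference to one product.
Every $(t-1)$-set has degree zero in $J$. So, fixing a vertex $o_i$ in each of the $t$ cosets, we have
\[
J=\sum_{e=x_1\cdots x_t}J(e)\prod_{i\le t}(x_i-o_i).
\]
Expand each nonzero term by (F3), with its own fresh vertices in the other $k-t$ parts.
A set of $j<t$ roots lies in at most $m^{t-1-j}$ products with $J\ne0$.
Together with the cliques of $H_0$, this gives a transversal signed decomposition of $H$ that is $(2^t,k^{O(1)}\sqrt\varepsilon)$-sparse.
Since $M$ is at least a large power of $k$, Lemma~\ref{lem:box}(ii) applies with $b=1$.
\end{proof}

\section{Construction of Steiner systems}\label{sec:final}

We now prove Theorem~\ref{thm:main}.
We pack $[n]$ with boxes and embed an absorber.
Each box then gives up a few edges, so that what is left of it is divisible.
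The absorber takes those edges together with the leave.

\paragraph{The parameters.}
Let $\mu>0$ be a small constant, and let $C$ be large in terms of $t$ and $\mu$.
Choose $M\in[n^\mu,2n^\mu]$ with $M\equiv k\pmod{t!N}$, so that $M$ is admissible.
Take $q$ and $m$ from Theorem~\ref{thm:multi}, and let $q'\in[M,M^2]$ be a power of $q$.
With $\eta=\mu/(4t)$, Theorem~\ref{thm:omni} holds with $D=\sqrt M$ for every graph on at most $n$ vertices.

There is a constant $\beta=\beta(t)$, with $m\le M^\beta$, for which the following holds.
\begin{itemize}
\item[($**$)] Let $g=m(q')^d$, with $M^\beta\le g\le n/M$. If $H\subseteq K_M[g]$ is divisible and has codegree at most $g/M^\beta$, then $K_M[g]\setminus H$ is decomposable.
\end{itemize}
Indeed, Theorem~\ref{thm:omni}(a) with $R=H$ gives a $(D,M^{t+1-\beta})$-sparse signed decomposition of $H$ whose cliques have transversal roots.
Apply Lemma~\ref{lem:box}(i) with $r=M$, $b=m$ and the field $\F_{q'}$.

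Fix such a $g$ with $M^{\beta+t+10}\le g\le M^{\beta+t+12}$.
If $\mu$ is small enough, Corollary~\ref{cor:boxes} packs $[n]$ with boxes $B\cong K_M[g]$, and the leave $L_0$ has codegree at most $n/g$.
A $(t-1)$-set lies in edges of at most $n/g$ boxes.

\paragraph{The reserve.}
In each box $B$ we choose a graph $R_B$, of codegree at most $M^{t+3}$, such that for every graph $J\subseteq B$ some $R'\subseteq R_B$ makes $J+R'$ divisible.

Use the layers of Section~\ref{sec:multi} over $\F_g$, and fix a basis of $\F_g$ over $\F_q$.
The \emph{weight} of a label is the sum of its coordinates, taken in $\{0,\dots,q-1\}$.
Call an edge \emph{light} if its label has weight less than $t$.
Suppose the edge $(y_i)$ is not light. Then we can remove basis vectors $b_1,\dots,b_t$ from its label, each removal lowering the weight.
All other edges of the octahedron on the pairs $\{y_i,\,y_i-b_i/c_i\}$ have smaller weight.
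By induction, modulo divisible vectors, every $J$ equals a combination $\sum j_ee$ of light edges with $0\le j_e<N$.

There are at most $M^t(1+\log_2g)^t\le M^{t+1}$ light layers.
By ($*$), we can choose $N-1$ bundles through each of them so that all the other layers of these bundles are distinct.
Let $R_B$ be the union of those other layers. There are at most $M^{t+3}$ of them.
The graph $R_B$ is a disjoint union of $N-1$ anti-edges on each light edge.
Taking $j_e$ of those on each $e$ gives the required $R'$.

Put $R=L_0\cup\bigcup_BR_B$. Its codegree is at most $\varepsilon n$, where $\varepsilon=M^{-\beta-6}\ge1/n$.

\paragraph{The absorber.}
Let $A$ be given by Theorem~\ref{thm:omni}(b) for $R$, and let $\sigma=M^{\beta+3}$.
For each box and each $(t-1)$-set, divide the edges of the box through that set into at most $Mg/\sigma$ \emph{groups} of size at most $\sigma$.
Map the fresh vertices of $A$ independently and uniformly to $[n]$. There are two kinds of bad event.
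\begin{enumerate}
\item The image of an edge has a repeated vertex or lies in $R$. This has probability $O(\varepsilon)$.
\item Two edges with different sets of fresh vertices land in a common group.
Each $t$-set shares a group with at most $t\sigma$ $t$-sets.
Exposing last a fresh vertex that lies in only one of the two edges bounds the probability by $O(\sigma/n)$.
We use this bound for the at most $tD$ edges that share a fresh vertex with a given edge.
The remaining edges are independent of it. By locality, the expected number of edges landing on a fixed $t$-set is $O(D\varepsilon)$, so they contribute $O(\sigma D\varepsilon)$ in total.
\end{enumerate}
The events sharing a variable with a given event thus have total probability $O(D^2\sigma\varepsilon)=O(M^{-2})$.
By (F4), some map avoids them all.
It is injective on edges, since edges with the same fresh vertices have different roots.
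Identify $A$ with its image.
Then $A$ is disjoint from $R$, and each group contains at most $D$ of its edges.
So $A\cap B$ has codegree at most $DMg/\sigma\le g/M^{\beta+1}$ for every box $B$.

\paragraph{The decomposition.}
For each $B$, choose $R'_B\subseteq R_B$ so that $H_B=(A\cap B)\cup R'_B$ is divisible.
Its codegree is at most $g/M^\beta$, so $B\setminus H_B$ is decomposable by ($**$).
Let $L=L_0\cup\bigcup_BR'_B\subseteq R$.
The complete graph on $[n]$ is the disjoint union of $A$, $L$ and the graphs $B\setminus H_B$.
It is divisible because $n$ is admissible, and $A$ is decomposable by Theorem~\ref{thm:omni}(b) applied to the empty graph.
Hence $L$ is divisible, and so $A\cup L$ is decomposable.
Together these decompositions form an $S(t,k,n)$. \qed

\section{Open Questions}

\begin{enumerate}
\item What is the least exponent $C$ in Theorem~\ref{thm:main}? Our proof gives a very large value. Can it be taken polynomial in $t$?
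\item The proof uses the local lemma and other random choices. Is there a system of order $k^{O(1)}$ in which the block through $t$ given points has an explicit formula?
\item Does a polynomial bound hold for decompositions into copies of an arbitrary $t$-graph on $k$ vertices? Lemma~\ref{lem:kits} relies on the large complete $t$-partite subgraphs of a clique.
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{BKLMO} B.~Barber, D.~K\"uhn, A.~Lo, R.~Montgomery and D.~Osthus. Fractional clique decompositions of dense graphs and hypergraphs. \emph{J. Combin. Theory Ser. B} 127, 2017.
\bibitem{Bla} J.~L. Blanchard. A construction for Steiner 3-designs. \emph{J. Combin. Theory Ser. A} 71, 1995.
\bibitem{BR} R.~H. Bruck and H.~J. Ryser. The nonexistence of certain finite projective planes. \emph{Canad. J. Math.} 1, 1949.
\bibitem{Chang} Y.~Chang. A bound for Wilson's theorem (III). \emph{J. Combin. Des.} 4, 1996.
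\bibitem{DKP} M.~Delcourt, T.~Kelly and L.~Postle. A short proof of the existence of $K_q^r$-absorbers. arXiv:2412.09710.
\bibitem{DP} M.~Delcourt and L.~Postle. Refined absorption: a new proof of the existence conjecture. arXiv:2402.17855.
\bibitem{Gab} E.~M. Gabidulin. Theory of codes with maximum rank distance. \emph{Problems Inform. Transmission} 21, 1985.
\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo and D.~Osthus. The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$. \emph{Mem. Amer. Math. Soc.} 284, 2023.
\bibitem{GJ} J.~E. Graver and W.~B. Jurkat. The module structure of integral designs. \emph{J. Combin. Theory Ser. A} 15, 1973.
\bibitem{GG} M.~Gromov and L.~Guth. Generalizations of the Kolmogorov--Barzdin embedding estimates. \emph{Duke Math. J.} 161, 2012.
\bibitem{HS} N.~Harvey and A.~Sahami. Explicit orthogonal arrays and universal hashing with arbitrary parameters. \emph{STOC}, 2024.
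\bibitem{HerS} M.~Herlihy and N.~Shavit. The topological structure of asynchronous computability. \emph{J. ACM} 46, 1999.
\bibitem{Ingham} A.~E. Ingham. On the difference between consecutive primes. \emph{Quart. J. Math.} 8, 1937.
\bibitem{K14} P.~Keevash. The existence of designs. arXiv:1401.3665.
\bibitem{K24} P.~Keevash. A short proof of the existence of designs. arXiv:2411.18291.
\bibitem{KLP} G.~Kuperberg, S.~Lovett and R.~Peled. Probabilistic existence of regular combinatorial structures. \emph{Geom. Funct. Anal.} 27, 2017.
\bibitem{Kuz} N.~N. Kuzjurin. On the difference between asymptotically good packings and coverings. \emph{European J. Combin.} 16, 1995.
\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, 1989.
\bibitem{MR} M.~Molloy and B.~Reed. \emph{Graph Colouring and the Probabilistic Method}. Springer, 2002.
\bibitem{Rodl} V.~R\"odl. On a packing and covering problem. \emph{European J. Combin.} 6, 1985.
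\bibitem{Wilson73} R.~M. Wilson. The necessary conditions for $t$-designs are sufficient for something. \emph{Utilitas Math.} 4, 1973.
\bibitem{Wilson75} R.~M. Wilson. An existence theory for pairwise balanced designs III. \emph{J. Combin. Theory Ser. A} 18, 1975.
\end{thebibliography}

\end{document}
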